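\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\renewcommand\phi\varphi
\renewcommand\epsilon\varepsilon
\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand\dist{\operatorname{dist}}

\begin{document}

\title[A curvature bound for planar height functions]
{A sharp curvature bound\\for height functions on planar graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This article concerns the surface tension $\sigma$ of integer-valued height
functions with convex nearest-neighbour potentials on shift-invariant planar
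graphs. We prove that $\det D^2\sigma\leq\pi^2$, as an inequality between
measures, away from the integer slopes. The bound holds for every such graph and
potential and at every temperature, and it is attained by the dimer model. It
implies that the equilibrium crystal has no facets of non-integer slope. On the
square lattice it also implies that $\sigma$ is continuously differentiable away
from the integer slopes; examples include the solid-on-solid model, the discrete
Gaussian model, and square ice. To obtain the bound, we carry the level set
argument from Lammers's proof of delocalisation over to a cylinder, where it
yields two exact inequalities between partition functions. These force a partial
Legendre transform of $\sigma$ to be subharmonic.
\end{abstract}

\maketitle

\section{Introduction}

Integer-valued height functions are the standard models for the surface of a
crystal. Their thermodynamics is encoded in one convex function, the
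\emph{surface tension} $\sigma$, which gives the free energy per unit area of a
surface of prescribed slope. Limit shapes minimise the integral of $\sigma$, and
the graph of its Legendre transform is the equilibrium shape of the crystal. This
shape consists of \emph{facets}, which correspond to conical points of $\sigma$,
and of a \emph{rounded} part, whose Gaussian curvature is governed by
$1/\det D^2\sigma$. For convex nearest-neighbour potentials in the plane, facets
are expected at integer slopes only, and $\sigma$ is expected to be
differentiable at every other slope. Physical arguments also predict that the
curvature takes a universal value at the edge of a facet~\cite{AAY}.

Let us summarise what is known. Sheffield~\cite{SHEFFIELD} proved that $\sigma$
is strictly convex, and that localised phases have integer slopes. The second
result concerns Gibbs measures, and provides no upper bound on $D^2\sigma$. For
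bipartite dimer models, Kenyon, Okounkov, and Sheffield~\cite{KOS} computed
$\sigma$ and found that $\det D^2\sigma=\pi^2$ away from the integer slopes. For
the six-vertex model, the Bethe Ansatz gives the behaviour of $\sigma$ along the
coordinate axes through the flat slope~\cite{DKKMT}. Durand and Lammers~\cite{DL}
recently connected differentiability of the surface tension to the
Berezinskii--Kosterlitz--Thouless transition, which is a transition of flat
surfaces. Fluctuations of tilted surfaces are understood to varying degrees at
high temperature~\cite{LO,OS} and at low temperature~\cite{LL}. For real-valued
heights with uniformly convex potentials, $\sigma$ is twice continuously
differentiable~\cite{AW}. For integer-valued models without an exact solution, we
know of no earlier result that excludes facets of fractional slope, or proves
differentiability, at all temperatures.

We prove that the dimer identity survives, for every convex potential on every
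shift-invariant planar graph, as the inequality $\det D^2\sigma\leq\pi^2$. Dimer
models are thus the stiffest planar height functions.

The starting point is the proof of delocalisation of Lammers~\cite{LAMMERS},
which combines two observations on level sets. By planarity, the sets
$\{\phi\geq1\}$ and $\{\phi\leq0\}$ cannot both percolate. By reflection of the
heights, a level set that shields a vertex from the boundary controls the
expected height at that vertex. The edge weights are split, using extra
randomness, so that the two observations can be applied at half-integer levels.
We run this argument on a cylinder, and apply it to the difference of two height
functions as in~\cite{SHEFFIELD}. Each of the two observations then turns into an
inequality between partition functions, with no loss in the constants.

\section{Main results}

We begin with the class of models. No restriction is placed on the degrees of the
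graph, and the potentials need not be symmetric.

\begin{definition}[shift-invariant planar graphs]
Throughout, $\mathbb G=(\mathbb V,\mathbb E)$ is a connected graph with a locally
finite planar embedding that is invariant under a rank-two lattice of
translations. We choose coordinates such that this lattice is $\Z^2$, with basis
$e_1,e_2$, and such that $0\in\mathbb V$. The edges are oriented in a
shift-invariant way, and $\mathbb E_0$ contains one edge from each orbit.
\end{definition}

\begin{definition}[height functions, convex potentials]
A \emph{height function} is a map $\phi:\mathbb V\to\Z$. Its gradient along the
edge $e=xy$ is $\nabla_e\phi:=\phi(y)-\phi(x)$. A \emph{convex potential} is a
shift-invariant family $V=(V_e)_{e\in\mathbb E}$ of convex functions
$V_e:\Z\to\R\cup\{\infty\}$ with $0<\sum_ke^{-V_e(k)}<\infty$. It is called
\emph{regular} if each $V_e$ is finite and $V_e(k)/|k|\to\infty$ as
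$|k|\to\infty$.
\end{definition}

The temperature is absorbed into $V$. We use the variational definition of the
surface tension from~\cite{SHEFFIELD}.

\begin{definition}[surface tension]
Let $\mu$ be a shift-invariant law on height functions modulo constants, with
integrable gradients. Its \emph{slope} is the vector $u$ with
$u_i=\mu(\phi(e_i)-\phi(0))$. Its \emph{specific entropy} $\mathcal S(\mu)$ is
the limit of $n^{-2}$ times the Shannon entropy of the gradients on
$\mathbb E_0+\{1,\dots,n\}^2$. The \emph{surface tension} is the convex function
\[
 \sigma(u):=\inf\Big\{\sum\nolimits_{e\in\mathbb E_0}\mu(V_e(\nabla_e\phi))
 -\mathcal S(\mu):\text{$\mu$ has slope $u$}\Big\}.
\]
Write $U$ for the interior of $\{\sigma<\infty\}$, and
$f(p):=\sup_u(p\cdot u-\sigma(u))$ for the Legendre transform of $\sigma$.
\end{definition}

\begin{definition}[facets, Monge--Amp\`ere measure]
Write $\partial\sigma(u)$ for the set of subgradients of $\sigma$ at $u$, and
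$\partial\sigma(E):=\bigcup_{u\in E}\partial\sigma(u)$. The function $f$ is
affine on $\partial\sigma(u)$, and we say that there is a \emph{facet of slope
$u$} if this set has positive area. The \emph{Monge--Amp\`ere measure} of
$\sigma$ assigns the area $|\partial\sigma(E)|$ to each Borel set $E\subset U$.
It has density $\det D^2\sigma$ wherever $\sigma$ is smooth.
\end{definition}

\begin{theorem}[curvature bound]\label{thm:main}
For any shift-invariant planar graph and any convex potential,
\[
 |\partial\sigma(E)|\leq\pi^2|E|
 \qquad\text{for every Borel set $E\subset U\smallsetminus\Z^2$.}
\]
\end{theorem}

The constant is optimal. Take the triangular lattice with edge directions $e_1$,
$e_2$, and $e_1+e_2$, and let each $V_e$ be zero on $\{0,1\}$ and infinite
elsewhere. This is the model of lozenge tilings, for which equality holds for
every $E$~\cite{KOS}. The first consequence of the theorem is the case in which
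$E$ is a point.

\begin{corollary}[facets]\label{cor:facets}
There is no facet with a slope in $U\smallsetminus\Z^2$.
\end{corollary}

\begin{corollary}[differentiability]\label{cor:diff}
Suppose that $\mathbb G$ is the square lattice or, more generally, that $\sigma$
is strictly convex on $U$. Then $\sigma$ is continuously differentiable on
$U\smallsetminus\Z^2$. Moreover, the set
$\mathcal R:=\partial\sigma(U\smallsetminus\Z^2)$ is open, and the
Monge--Amp\`ere measure of $f$ on $\mathcal R$ is at least $\pi^{-2}$ times
Lebesgue measure.
\end{corollary}

This covers the potentials $\beta|k|^\gamma$ on the square lattice for all
$\beta>0$ and $\gamma\geq1$, and hence the solid-on-solid and discrete Gaussian
models at every temperature. It also covers uniformly random Lipschitz functions.
Square ice is obtained by restricting all gradients to $\{0,1\}$. In that case
$U=(0,1)^2$ contains no integer points, so that $\sigma$ is continuously
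differentiable on all of $U$.

\section{Proof strategy}

Suppose that $V$ is regular; the general case follows by approximation. We study
the partial Legendre transform
\begin{equation}\label{eq:F}
 F(\rho,h):=\sup_v\,(hv-\sigma(\rho,v))=\inf_q\,(f(q,h)-q\rho),
\end{equation}
which is concave in $\rho$ and convex in $h$. For smooth functions one has
$\det D^2\sigma=-\partial_\rho^2F/\partial_h^2F$. The goal is therefore the
\emph{linear} inequality $\partial_\rho^2F+\pi^2\partial_h^2F\geq0$, which may be
averaged against test functions.

\begin{enumerate}
\item\label{step1} We approximate $F$ by the free energy $F_L$ of a cylinder of
circumference $L$, around which the height increases by the integer $\rho L$. A
height function on the cylinder of circumference $2L$ is viewed as two sheets
above the smaller cylinder. Given their sum, the difference $\psi$ of the two
sheets has symmetric convex potentials. The shift by $L$ exchanges the sheets,
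and thus acts on $\psi$ as a reflection.

\item\label{step2} If the increase around the large cylinder is odd, then this
shift exchanges $\{\psi\geq1\}$ and $\{\psi\leq0\}$. By planarity, neither level
set can then encircle the cylinder. This allows us to unfold $\psi$ at height
$\frac12$, which produces two separate height functions on the small cylinder.
The result is an upper bound on $F_{2L}$ in terms of $F_L$.

\item\label{step3} Next, let $\psi$ be the difference of two independent samples
on the small cylinder, and consider the mean of $i^{\psi(z)-\psi(o)}$, where $o$
and $z$ lie at opposite ends. A cluster of $\{\psi\geq1\}$ or $\{\psi\leq-1\}$
that encircles the cylinder shields $z$ from $o$, and a reflection cancels the
contribution of such configurations. The others can be glued into height
functions on the large cylinder. The result is a lower bound on $F_{2L}$ in terms
of the small cylinder at the complex field $h+i\pi/2L$.

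\item\label{step4} The logarithm of the modulus of a partition function is
subharmonic in the field. Step~\ref{step3} therefore bounds $L^2(F_L-F)$ from
above by $\frac{\pi^2}6\partial_h^2F$, on average over $h$. Step~\ref{step2}
bounds $-\partial_\rho^2F$ in terms of the same finite-size corrections, but sees
nothing at the points of $\frac1L\Z$. After averaging over $L$, only the integers
remain unseen.
\end{enumerate}

\section{Discussion}

\subsection{Role of the conditions in the main result}
The integer slopes must be excluded, since the solid-on-solid model has a facet
of slope zero at low temperature~\cite{BEF}. Planarity cannot be dropped either.
Start from square ice, and add the potentials $|k-1|\log c$ and $|k|\log c$ on
the diagonals $e_1+e_2$ and $e_1-e_2$ respectively. This is the six-vertex model
with weights $(1,1,c)$. All potentials are convex for $c\geq1$, but the diagonals
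cross. For $c>2$ the exact solution has a facet of slope $(\frac12,\frac12)$,
namely the antiferroelectric phase~\cite{LW}.

\subsection{What remains open}
We obtain one derivative of $\sigma$, whereas $\sigma$ should be smooth on
$U\smallsetminus\Z^2$. On graphs other than the square lattice, strict convexity
is a hypothesis of Corollary~\ref{cor:diff}, because~\cite{SHEFFIELD} is written
for $\Z^d$. Theorem~\ref{thm:main} and Corollary~\ref{cor:facets} do not need it.
Finally, the conjectured Gaussian scaling limit would give $\phi(x)-\phi(0)$ a
variance asymptotic to $(\pi^2\det D^2\sigma)^{-1/2}\log|x|$. The theorem then
suggests that the constant $\pi^{-2}$ of the dimer model is the smallest possible
one. We prove no statement about variances.

\subsection{Relation to other works}
From~\cite{LAMMERS} we take the argument described in the introduction, rather
than the delocalisation theorem. The reflection of clusters of the difference of
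two height functions is Sheffield's cluster swapping~\cite{SHEFFIELD}; see
also~\cite{CAP} for its formulation with random Lipschitz constraints. The map in
Lemma~\ref{lemma:levy} is an analogue, for integer heights, of the L\'evy
transformation that Lupu and Werner~\cite{LUPUWERNER} found for the Gaussian free
field on a metric graph. The use of a shortest winding cycle in
Lemma~\ref{lemma:unfold} goes back to Hedlund~\cite{HEDLUND}. Comparisons between
a graph and its covers were proved by Ruozzi~\cite{RUOZZI} for log-supermodular
models, and by Csikv\'ari~\cite{CSIKVARI} for matchings in bipartite graphs.

For dimers, $U$ is the interior of a Newton polygon and $\mathcal R$ is
essentially an amoeba. The bound $|\mathcal R|\leq\pi^2|U|$, which follows from
Theorem~\ref{thm:main}, is thus a counterpart of the bound of Passare and
Rullg\aa rd~\cite{PR} on the area of an amoeba.

\section{Proof of the main results}

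Subsection~\ref{subsec:level} contains Steps~\ref{step1}--\ref{step3}, and is the
only place where planarity is used. Subsection~\ref{subsec:quoted} lists the
results that we quote. Subsection~\ref{subsec:thermo} relates cylinders to the
surface tension, and Subsection~\ref{subsec:subharmonic} contains
Step~\ref{step4}. The main results are derived in Subsection~\ref{subsec:final}.

\subsection{Level sets on a cylinder}\label{subsec:level}

Let $T$ be the shift by $Le_1$, and let $S$ be a connected $T$-invariant subgraph
of $\mathbb G$ that lies in a horizontal strip. Then $S/T$ is a finite multigraph
embedded in a cylinder. We say that a simple cycle of $S/T$ \emph{winds} if it is
not contractible. Fix vertices $o$ and $z$ of $S$ which are incident to its lower
and upper unbounded face respectively. Planarity enters through two facts.
\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} A winding cycle goes around the cylinder exactly once. Thus, if a
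path from $x$ to $T^kx$ is projected to $S/T$ and decomposed into simple cycles
and backtracking steps, then at least $|k|$ of the cycles wind.
\item\label{P2} In $S/T$, each path from $o$ to $z$ meets each winding cycle.
\end{enumerate}

In this subsection the functions $V_e$ are finite, convex, and superlinear, but
they need only be invariant under $T$. Write $\Omega_N$ for the set of height
functions on $S$, modulo constants, with $\phi\circ T=\phi+N$. Define
\[
 w(\phi):=\prod\nolimits_{e\in S/T}e^{-V_e(\nabla_e\phi)},
 \qquad
 Z(N):=\sum\nolimits_{\phi\in\Omega_N}w(\phi).
\]
Define $\tilde Z(M)$ in the same way, with $T^2$ in place of $T$.

\begin{proposition}[doubling inequalities]\label{prop:doubling}
For all integers $M$ and $N$,
\begin{gather}
 \tilde Z(M)\leq\sum\nolimits_{k\in\Z}Z(k)Z(M-k),\label{eq:upper}\\
 \tilde Z(2N)\geq
 \Big|\sum\nolimits_{\phi\in\Omega_N}w(\phi)\,i^{\phi(z)-\phi(o)}\Big|^2.
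 \label{eq:lower}
\end{gather}
\end{proposition}

We first reduce the proposition to a counting problem. Write $M=2N+\epsilon$ with
$\epsilon\in\{0,1\}$, and let $s$ range over the gradients of the elements of
$\Omega_M$. All congruences below are modulo two. By convexity, the function
\[
 W_e(d):=\exp\big(-V_e(\tfrac{s_e+d}2)-V_e(\tfrac{s_e-d}2)\big),
 \qquad d\equiv s_e,
\]
is even, and decreases to zero in $|d|$. It can therefore be split as
$W_e(d)=\sum_r\alpha_e(s_e,r)1_{|d|\leq r}$ with $\alpha_e\geq0$, where the sum
runs over the integers $r\geq0$ with $r\equiv s_e$. For a $T$-invariant family
$r=(r_e)$ of such integers, put $\alpha(s,r):=\prod_{e\in S/T}\alpha_e(s_e,r_e)$.
Call a height function $\psi$ on $S$ \emph{feasible} if $|\nabla_e\psi|\leq r_e$
and $\nabla_e\psi\equiv r_e$ for all $e$, and define
\[
 \mathcal D_m:=\{\psi\text{ feasible}:\psi\circ T=\psi+m\},
 \qquad
 \mathcal T_\epsilon:=\{\psi\text{ feasible}:\psi\circ T=\epsilon-\psi\}.
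\]
Let $d_m=d_{-m}$ be the number of elements of $\mathcal D_m$ modulo constants.

A pair $(\phi,\phi')\in\Omega_k\times\Omega_{M-k}$ is encoded bijectively by
$s=\nabla(\phi+\phi')$ and by $\psi=\phi-\phi'$ modulo constants. Its weight is
$\prod_eW_e(\nabla_e\psi)$. A function $\Phi$ with $\Phi\circ T^2=\Phi+M$ is
encoded by
\[
 s=\nabla(\Phi\circ T+\Phi),\qquad\psi=\Phi\circ T-\Phi-N.
\]
Then $\psi\circ T=\epsilon-\psi$, and the weight of $\Phi$ is again
$\prod_eW_e(\nabla_e\psi)$. Each pair $(s,\psi)$ with
$\psi\circ T=\epsilon-\psi$ and $\nabla\psi\equiv s$ arises exactly once, with
$\nabla\Phi=(s-\nabla\psi)/2$. Thus
$\tilde Z(M)=\sum_{s,r}\alpha(s,r)|\mathcal T_\epsilon|$. Expanding the
right-hand sides in the same way, we see that it suffices to prove, for fixed
$r$, that
\begin{equation}\label{eq:counting}
 |\mathcal T_\epsilon|\leq\sum_{m\in\Z}d_m,
 \qquad
 \Big|\sum_{\psi\in\mathcal D_0,\,\psi(o)=0}i^{\psi(z)}\Big|\leq|\mathcal T_0|.
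\end{equation}

Let $\psi$ be feasible. Call the edge $xy$ \emph{rigid} if
$|\psi(x)|+|\psi(y)|>r_{xy}$, or equivalently if $|\psi(x)+\psi(y)|>r_{xy}$. The
two values are then nonzero and of equal sign. A \emph{cluster} is a connected
component of the set $\{\psi\neq0\}$ equipped with the rigid edges. Each cluster
lies in $\{\psi\geq1\}$ or in $\{\psi\leq-1\}$. The feasible functions with
absolute value $|\psi|$ are obtained precisely by choosing one sign for each
cluster. Elements of $\mathcal D_0$ are functions on $S/T$, and a cluster in
$S/T$ is said to wind if it contains a winding cycle.

\begin{lemma}\label{lemma:signs}
The number of $\psi\in\mathcal D_0$ without a winding cluster equals
$|\mathcal T_0|$.
\end{lemma}

\begin{proof}
Fix the $T$-invariant function $|\psi|$. If some cluster winds, then
by~\ref{P1} some vertex $x$ of $S$ is in the same cluster as $Tx$, so that no
choice of signs gives an element of $\mathcal T_0$. Otherwise $T$ permutes the
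clusters in $S$ freely. In that case both an element of $\mathcal D_0$ and an
element of $\mathcal T_0$ amount to one sign for each orbit.
\end{proof}

We now pass to the level $\frac12$. For feasible $\psi$, define
\[
 a(x):=|\psi(x)-\tfrac12|-\tfrac12,
 \qquad
 J_{xy}:=\max\{0,\,r_{xy}-a(x)-a(y)\}.
\]
These are nonnegative integers. We view $J_e$ as the length of the edge $e$, and
write $\dist$ for the associated distance.

\begin{lemma}\label{lemma:levy}
The length $J_e$ is odd if and only if $e$ joins $\{\psi\leq0\}$ to
$\{\psi\geq1\}$. In particular, $a$ determines $\psi$ up to the reflection
$\psi\mapsto1-\psi$.

Let $\ell$ be a height function with $|\nabla\ell|\leq J$ and
$\nabla\ell\equiv J$. Then $\hat\psi:=\ell-a$ is feasible, and the numbers
$t_{xy}:=\frac12(\hat\psi(x)+\hat\psi(y)+r_{xy})$ satisfy
\begin{equation}\label{eq:t}
\begin{aligned}
 t_{xy}&\geq\max\{\ell(x),\ell(y)\}&&\text{if $\ell(x)\neq\ell(y)$,}\\
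 t_{xy}&\leq\max\{\ell(x),\ell(y)\}&&\text{if $|\ell(x)-\ell(y)|=J_{xy}$.}
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
Put $b:=r_{xy}-a(x)-a(y)$. If $x$ and $y$ lie in the same level set, then
$\nabla a=\pm\nabla\psi$ on this edge, and $b$ is even. Otherwise
$a(x)+a(y)+1=|\nabla\psi|$, so that $b$ is odd and positive. This proves the
first part.

If $J_{xy}=0$, then $\nabla\hat\psi=-\nabla a=\pm\nabla\psi$. If $J_{xy}>0$, then
$|\nabla\hat\psi|\leq b+a(x)+a(y)=r_{xy}$, and the two sides have the same
parity. Hence $\hat\psi$ is feasible. Finally,
$t_{xy}=\frac12(\ell(x)+\ell(y)+b)$. In the first case of~\eqref{eq:t} we have
$b=J_{xy}\geq|\nabla\ell|$, and in the second case $b\leq J_{xy}=|\nabla\ell|$.
\end{proof}

By the first part of the lemma, the parity of the length of a path depends on its
endpoints only. The distance from any fixed vertex is therefore a valid choice
for $\ell$. If $\psi\in\mathcal D_0\cup\mathcal T_1$, then $a$ and $J$ are
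$T$-invariant, and we write $g(\psi)$ for the least length of a winding cycle.

\begin{lemma}\label{lemma:unfold}
The number of $\psi\in\mathcal D_0\cup\mathcal T_1$ with $g(\psi)\geq1$ is at
most $\sum_{m\neq0}d_m$.
\end{lemma}

\begin{proof}
Write $g=g(\psi)$, and let $x_0$ be a vertex of $S$ above a shortest winding
cycle. By~\ref{P1}, $\dist(x_0,T^kx_0)=|k|g$ for all $k$. The integers
$\dist(T^{-k}x_0,x)-kg$ are nonincreasing in $k$ and at least $-\dist(x_0,x)$, so
they are eventually equal to some $\ell(x)$. The function $\ell$ satisfies the
hypotheses of Lemma~\ref{lemma:levy}, as well as $\ell(x_0)=0$ and
$\ell\circ T=\ell+g$. Thus $\hat\psi=\ell-a$ belongs to $\mathcal D_g$.

We claim that $\ell(x)$ is the least integer $j$ such that $\hat\psi$ is
unbounded below on the connected component of $x$ in $\{e:t_e\leq j\}$. For large
$k$, we have $\ell(x)-\ell(T^{-k}x_0)=\dist(T^{-k}x_0,x)$. Hence $\ell$ increases
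by $J_e$ along each edge of a geodesic from $T^{-k}x_0$ to $x$.
By~\eqref{eq:t}, these edges have $t_e\leq\ell(x)$. Since
$\hat\psi(T^{-k}x_0)\to-\infty$, the integer $j=\ell(x)$ has the stated property.
If $j<\ell(x)$, then~\eqref{eq:t} confines the component of $x$ to
$\{\ell\geq\ell(x)\}$, where $\hat\psi$ is bounded below. This proves the claim.

By the claim, $\hat\psi$ determines $\ell$, and adding a constant to $\hat\psi$
adds the same constant to the result. So $\hat\psi$ modulo constants determines
$a=\ell-\hat\psi$, which leaves at most two possibilities for $\psi$. The number
in the statement is therefore at most $2\sum_{m\geq1}d_m$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:doubling}]
We verify~\eqref{eq:counting} in three parts.

\emph{The first inequality for $\epsilon=1$.} For $\psi\in\mathcal T_1$, the
shift $T$ exchanges $\{\psi\leq0\}$ and $\{\psi\geq1\}$. A winding cycle lifts to
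a path from some $x$ to $Tx$, which cannot stay in one of these sets. Thus
$g(\psi)\geq1$, and Lemma~\ref{lemma:unfold} applies.

\emph{The first inequality for $\epsilon=0$.} For $\psi\in\mathcal D_0$, call the
integer $k$ \emph{free} if $\psi-k$ has no winding cluster. By
Lemma~\ref{lemma:signs}, $|\mathcal T_0|$ is the number of free integers, summed
over $\psi\in\mathcal D_0$ modulo constants. A positive winding cluster of
$\psi-k$ persists when $k$ decreases, and a negative one persists when $k$
increases. The free integers therefore form an interval.

Suppose that $0$ and $1$ are both free. A cycle of length zero lies in
$\{\psi\geq1\}$ or in $\{\psi\leq0\}$. In the first case its edges satisfy
$\psi(x)+\psi(y)-2\geq r_{xy}$, and are rigid for $\psi$. In the second case they
satisfy $-\psi(x)-\psi(y)\geq r_{xy}$, and are rigid for $\psi-1$. The cycle does
not wind in either case, so $g(\psi)\geq1$. It follows that the number of free
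integers is at most $1+|\{k:g(\psi-k)\geq1\}|$. Summing over $\psi$ and applying
Lemma~\ref{lemma:unfold} gives $|\mathcal T_0|\leq d_0+\sum_{m\neq0}d_m$.

\emph{The second inequality.} We work in $S/T$, with the finite set
$\mathcal D:=\{\psi\in\mathcal D_0:\psi(o)=0\}$. For $\psi\in\mathcal D$, take
$\ell:=\dist(o,\cdot)$. Then $\hat\psi=\ell-a$ belongs to $\mathcal D$. As in the
previous proof, \eqref{eq:t} shows that $\ell(x)$ is the least $j\geq0$ such that
$x$ is connected to $o$ in $\{e:t_e\leq j\}$. Thus $\hat\psi$ determines $a$, and
hence $\psi$, because $\psi(o)=0$. The map $\psi\mapsto\hat\psi$ is therefore a
bijection of $\mathcal D$, and
\begin{equation}\label{eq:phase}
 \sum_{\psi\in\mathcal D}i^{\psi(z)}=\sum_{\psi\in\mathcal D}i^{\dist(o,z)-a(z)}.
\end{equation}

Suppose that $\psi$ has a winding cluster. Select one, say $Q$, by a rule that
depends on $|\psi|$ only, and note that $o\notin Q$. A rigid edge satisfies
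$|\psi(x)|+|\psi(y)|\geq r_{xy}+2$ by parity, and so has length zero whatever the
signs. By~\ref{P2},
\[
 \dist(o,z)=\dist(o,Q)+\dist(Q,z).
\]
Now change the sign of $Q$ from negative to positive. This lowers $a$ by one on
$Q$. An edge with exactly one endpoint in $Q$ is not rigid, so that
$r_{xy}-a(x)-a(y)\geq0$, and its length increases by one. Hence $\dist(o,Q)$
increases by one. If $z\notin Q$, then so does $\dist(Q,z)$, and if $z\in Q$,
then $a(z)$ decreases by one. In both cases the exponent on the right
in~\eqref{eq:phase} increases by two, and the two terms cancel. The number of
remaining terms is $|\mathcal T_0|$ by Lemma~\ref{lemma:signs}.
\end{proof}

\subsection{Results from the literature}\label{subsec:quoted}

Apart from textbook convex analysis and entropy inequalities, we use the
following three theorems.

\begin{theorem}[Halikias, Klartag, Slomka, {\cite[Theorem~1.2]{HKS}}]
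\label{thm:HKS}
Suppose that the functions $f_1,f_2,f_3:\Z^n\to[0,\infty)$ satisfy
$f_1(x)f_2(y)\leq f_3(\lfloor\frac{x+y}2\rfloor)f_3(\lceil\frac{x+y}2\rceil)$ for
all $x$ and $y$, where the rounding is coordinatewise. Then
$\sum f_1\cdot\sum f_2\leq(\sum f_3)^2$.
\end{theorem}

\begin{theorem}[Alexandrov; see {\cite[Chapter~2]{FIGALLI}}]\label{thm:MA}
If finite convex functions on an open convex subset of $\R^2$ converge locally
uniformly, then their Monge--Amp\`ere measures converge vaguely. If the
Monge--Amp\`ere measure of such a function is at least a positive multiple of
Lebesgue measure, then the function is strictly convex.
\end{theorem}

\begin{theorem}[Sheffield, {\cite[Chapter~8]{SHEFFIELD}}]\label{thm:strict}
If $\mathbb G$ is the square lattice, with any convex potential that is invariant
under a full-rank sublattice, then $\sigma$ is strictly convex on $U$.
\end{theorem}

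\subsection{The free energy of a cylinder}\label{subsec:thermo}

In this subsection and the next, $V$ is regular. Then $\sigma$ is finite
everywhere, as one sees from the height function
$x\mapsto\lfloor u\cdot x+\xi\rfloor$ with $\xi$ uniform in $[0,1)$.

Fix a finite connected subgraph $K$ that contains $\mathbb E_0$ and the vertices
$0$, $e_1$, and $e_2$. Fix an integer $R$ such that $K+v$ is disjoint from $K$
whenever $\|v\|_\infty\geq R$. Let the box $B_{m,n}$ be the union of the graphs
$K+v$ over $0\leq v_1<m$ and $0\leq v_2<n$, and let the strip $S_n$ be their
union over $v_1\in\Z$ and $0\leq v_2<n$. Choose a path in $K$ from $0$ to $e_i$,
and let $j^i_e$ be the signed number of times that its translates traverse $e$.
For $p\in\R^2$, define the regular potential
\[
 V^p_e(k):=V_e(k)-(p_1j^1_e+p_2j^2_e)k.
\]
Its surface tension is $\sigma(u)-p\cdot u$. Write $Y^p_{m,n}$ for the partition
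function of $V^p$ on $B_{m,n}$, where the sum runs over all height functions
modulo constants. Write $Z^p_{L,n}(N)$ for the partition function $Z(N)$ of
Subsection~\ref{subsec:level}, with $S=S_n$ and the potential $V^p$, and
$Z^p_{L,n}$ for its sum over $N$.

We make repeated use of the following \emph{cutting bound}. A configuration is
determined by its gradients. Any partition function is therefore at most the
product of the partition functions of given edge-disjoint connected subgraphs,
times a constant for each remaining edge.

\begin{lemma}[variational principle]\label{lemma:box}
The function $f$ is finite, and $\frac1{mn}\log Y^p_{m,n}\to f(p)$ as
$m,n\to\infty$. Moreover, $\log Y^p_{m,n}\geq mnf(p)-C(m+n)$ for some $C=C(p)$.
\end{lemma}

\begin{proof}
The argument is classical. The upper limit $\bar f$ is finite, by the cutting
bound and by considering constant height functions. Cutting a large box into
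copies of $B_{m,n}$ gives $(m+R)(n+R)\bar f\leq\log Y^p_{m,n}+C(m+n)$. This
proves the lemma with $\bar f$ in place of $f(p)$.

For any law on the configurations in a box, the entropy minus the mean energy is
at most the logarithm of the partition function. Hence $f(p)\leq\bar f$. Equality
holds for the Boltzmann distribution on $B_{n,n}$. Its mean energy is $O(n^2)$,
because the entropy is at most half the mean energy plus $O(n^2)$. The averages
of its translates therefore have uniformly integrable gradients, and converge
along a subsequence to a shift-invariant law $\mu$. By subadditivity and
concavity of entropy and by Fatou's lemma,
$\mathcal S(\mu)-\sum_{e\in\mathbb E_0}\mu(V^p_e(\nabla_e\phi))\geq\bar f$. Thus
$f(p)\geq\bar f$.
\end{proof}

Fix $L$ and $N$. By an \emph{end term} we mean an affine function of the
gradients within bounded distance of the two ends of the cylinder $S_n/T$, with
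bounded coefficients. The bounds may depend on everything except $n$. Choose $o$
and $z$ with first coordinate in $[0,L)$; they are then within bounded distance
of $0$ and $ne_2$. By telescoping, for $\phi\in\Omega_N$,
\begin{equation}\label{eq:field}
 \sum_{e\in S_n/T}(qj_e^1+hj_e^2)\nabla_e\phi
 =qnN+hL(\phi(z)-\phi(o))+\text{an end term}.
\end{equation}

\begin{lemma}\label{lemma:cylinder}
The limit
\[
 F_L(N/L,h):=\lim_{n\to\infty}\frac1{Ln}\log Z^{(0,h)}_{L,n}(N)
\]
exists, and does not change when an end term is added to the energy. It is convex
in $h$ and concave in $N$. After linear interpolation in the first variable, we
have $F_L\geq F$, and $F_L\to F$ locally uniformly. Finally,
\begin{equation}\label{eq:odd}
 2F_{2L}(\rho,h)\leq F_L(\rho-\tfrac1{2L},h)+F_L(\rho+\tfrac1{2L},h)
 \qquad\text{for $\rho\in\tfrac1{2L}+\tfrac1L\Z$.}
\end{equation}
\end{lemma}

\begin{proof}
\emph{Existence.} Abbreviate the partition function to $Z_n$. It is at least
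exponentially small in $n$, and the cutting bound gives
$Z_{n+n'+R}\leq CZ_nZ_{n'}$. So the limit exists and is finite. It is convex in
$h$ by H\"older's inequality. Let $Z_n^\pm$ be obtained by adding and subtracting
an end term. Cutting off the ends gives $Z_n^\pm\leq CZ_{n-C}$, and the
Cauchy--Schwarz inequality gives $Z_n^2\leq Z_n^+Z_n^-$. Thus all three sequences
have the same growth rate.

\emph{Concavity.} If $\phi\in\Omega_{N-1}$ and $\phi'\in\Omega_{N+1}$ vanish at
$o$, then $\lfloor\frac{\phi+\phi'}2\rfloor$ and $\lceil\frac{\phi+\phi'}2\rceil$
belong to $\Omega_N$. On each edge their gradients differ by at most one, and
have the same sum as those of $\phi$ and $\phi'$. By convexity, the product of
the two weights does not decrease. Theorem~\ref{thm:HKS}, applied to the heights
on a fundamental domain of $T$, gives $Z(N-1)Z(N+1)\leq Z(N)^2$.

\emph{Sums over $N$.} The cylinder contains $\lfloor n/R\rfloor$ disjoint winding
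cycles, so that $\sum_e|\nabla_e\phi|\geq|N|\lfloor n/R\rfloor$ on $\Omega_N$.
Hence $Z^p_{L,n}(N)\leq C^{Ln}e^{-|N|\lfloor n/R\rfloor}$, and each sum over $N$
has the growth rate of its largest term. Now~\eqref{eq:odd} follows
from~\eqref{eq:upper} and concavity. In view of~\eqref{eq:field}, we also obtain
\[
 f_L(q,h):=\lim_{n\to\infty}\frac1{Ln}\log Z^{(q,h)}_{L,n}
 =\max_\rho\,(F_L(\rho,h)+q\rho).
\]

\emph{Convergence.} Cutting the cylinder into copies of $B_{L-R,L}$ shows that
$\limsup_Lf_L\leq f$. We prove below that $f_L\geq f$. By concavity,
$F_L(\rho,h)=\inf_q(f_L(q,h)-q\rho)$, so~\eqref{eq:F} then gives $F_L\geq F$ and
$F_L\to F$ pointwise. Pointwise convergence of finite concave-convex functions is
locally uniform.

To prove that $f_L\geq f$, fix $p$ and $n$. Let $G$ be the sum of
$|\nabla_e\phi|$ over the first and last $R$ columns of translates of $K$ in
$B_{m,n}$. By the cutting bound, the mean of $e^G$ in this box is at most
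$C_nY^p_{m-4R,n}/Y^p_{m,n}$. This ratio is bounded along a sequence $m\to\infty$,
since $Y^p_{m,n}$ decays at most exponentially. For these $m$, the configurations
with $G\leq C_n$ carry half of the weight. Place such configurations around a
cylinder of large circumference $L'$, at spacing $m+R$. Their additive constants
and the remaining heights may be chosen such that all other gradients are bounded
in terms of $C_n$. Hence
\[
 \liminf_{L'\to\infty}\frac1{L'}\log Z^p_{L',n}
 \geq\frac{\log Y^p_{m,n}-C_n}{m+R}.
\]
Letting $m\to\infty$, Lemma~\ref{lemma:box} shows that the left side is at least
$nf(p)-C$, with $C$ independent of $n$. Summing~\eqref{eq:upper} over $M$ gives
$Z^p_{2L,n}\leq(Z^p_{L,n})^2$. By taking $L'=2^kL$, we conclude that
$\frac1L\log Z^p_{L,n}\geq nf(p)-C$. Now divide by $n$.
\end{proof}

\subsection{Proof of subharmonicity}\label{subsec:subharmonic}

\begin{proposition}\label{prop:subharmonic}
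Let $\chi$ and $\eta$ be smooth nonnegative functions with compact support in
$\R$ and in $\R\smallsetminus\Z$ respectively. Then
\[
 \iint F(\rho,h)\big(\eta''(\rho)\chi(h)+\pi^2\eta(\rho)\chi''(h)\big)
 \,d\rho\,dh\geq0.
\]
\end{proposition}

Fix $\chi$ and $\eta$, and define
\[
 c_L(\rho):=L^2\int(F_L-F)(\rho,h)\chi(h)\,dh,
 \qquad
 \kappa(\rho):=\pi^2\int F(\rho,h)\chi''(h)\,dh.
\]
Both functions are continuous and nonnegative. Below, $o(1)$ refers to the limit
$L\to\infty$, and is uniform for $\rho$ in compact sets.

\begin{lemma}\label{lemma:correction}
For $\rho\in\frac1L\Z$, we have $c_L(\rho)\leq\frac16\kappa(\rho)+o(1)$.
\end{lemma}

\begin{proof}
Let $N=\rho L$ and $\theta=\pi/2L$. With $w$ the weight for the potential $V$ on
$S_n$, consider
\[
 u_n(\zeta):=\frac1{Ln}\log\Big|\sum\nolimits_{\phi\in\Omega_N}
 w(\phi)e^{\zeta L(\phi(z)-\phi(o))}\Big|,\qquad\zeta\in\mathbb C.
\]
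The sum is entire because $V$ is regular, so $u_n$ is subharmonic. Also
$u_n(\bar\zeta)=u_n(\zeta)\leq u_n(\operatorname{Re}\zeta)$. For real $h$,
Lemma~\ref{lemma:cylinder} and~\eqref{eq:field} give $u_n(h)\to F_L(\rho,h)$.

The factor $e^{hL(\phi(z)-\phi(o))}$ can be absorbed into the potentials on a
path from $o$ to $z$ and on its translates under $T$. We apply~\eqref{eq:lower}
to these potentials. Since $e^{i\theta L}=i$, it bounds $u_n(h\pm i\theta)$ by
$\frac1{2Ln}\log\tilde Z(2N)$. On the double cover, the absorbed exponent equals
$2hL(\Phi(z)-\Phi(o))$ up to an end term. This upper bound therefore converges to
$F_{2L}(\rho,h)$. Both limits are locally uniform in $h$, by convexity.

Run a planar Brownian motion from $h$ until it leaves the rectangle
\[
 \{\zeta:|\operatorname{Re}\zeta-h|<L^{-1/2},\
 |\operatorname{Im}\zeta|<\theta\},
\]
and write $h+X+iX'$ for the exit point and $\mathbf E$ for the expectation. The
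law of $X$ is symmetric and does not depend on $h$. Moreover $|X|\leq L^{-1/2}$
and $\mathbf E X^2=\mathbf E(X')^2\leq\theta^2$. The harmonic function
$\cosh(Lx/2)\cos(Ly/2)$ shows that the exit is through a vertical side with
probability $O(e^{-\sqrt L/2})$. The submean inequality gives, in the limit
$n\to\infty$,
\[
 F_L(\rho,h)\leq\mathbf E\,F_{2L}(\rho,h+X)+O(e^{-\sqrt L/2}).
\]
Integrate against $\chi$, and use that
$\mathbf E\,\chi(h-X)=\chi(h)+\frac12\chi''(h)\mathbf EX^2+O(L^{-5/2})$. Since
$F_{2L}\to F$ and $\kappa\geq0$, we obtain
\[
 \int(F_L-F_{2L})(\rho,h)\chi(h)\,dh\leq\frac{\kappa(\rho)+o(1)}{8L^2}.
\]
Summing this over $L,2L,4L,\dots$ proves the lemma, as
$\frac18\cdot\frac43=\frac16$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:subharmonic}]
The function $H(\rho):=\int F(\rho,h)\chi(h)\,dh$ is concave, so $\nu:=-H''$ is a
locally finite measure. We must show that
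\[
 \int\eta\,d\nu\leq I:=\int\eta(\rho)\kappa(\rho)\,d\rho.
\]
Write $\|x\|$ for the distance from $x$ to $\Z$. Let
$\rho\in\frac1{2L}+\frac1L\Z$ and $\rho_\pm:=\rho\pm\frac1{2L}$. Then
\begin{align*}
 \frac L2\int_{[\rho_-,\rho_+]}\|Lx\|\,\nu(dx)
 &=L^2\Big(H(\rho)-\frac{H(\rho_-)+H(\rho_+)}2\Big)\\
 &\leq\frac{c_L(\rho_-)+c_L(\rho_+)}2-\frac{c_{2L}(\rho)}4,
\end{align*}
where the equality is Taylor's formula and the inequality is~\eqref{eq:odd}.

Define $A_L:=\frac1L\sum_{\rho\in\Z/L}\eta(\rho)c_L(\rho)$.
Lemma~\ref{lemma:correction} gives $0\leq A_L\leq I/6+o(1)$. Applied to $c_{2L}$
at the points of $\frac1L\Z$, it also gives
\[
 \frac1L\sum_{\rho\in\frac1{2L}+\frac1L\Z}\eta(\rho)c_{2L}(\rho)
 =2A_{2L}-\frac1L\sum_{\rho\in\frac1L\Z}\eta(\rho)c_{2L}(\rho)
 \geq2A_{2L}-\frac I6-o(1).
\]
Multiply the earlier inequality by $\eta(\rho)/L$ and sum over $\rho$. Since
$\eta$ is uniformly continuous and the numbers $c_L(\rho_\pm)$ are bounded, this
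yields
\[
 \frac12\int\eta(x)\|Lx\|\,\nu(dx)\leq A_L-\frac12A_{2L}+\frac I{24}+o(1).
\]
Now replace $L$ by $2^kL$, multiply by $2^{-k}$, and sum over $k\geq0$. The right
side telescopes. In terms of the continuous periodic function
$\tau(x):=\sum_{k\geq0}2^{-k}\|2^kx\|$, the result is
\begin{equation}\label{eq:takagi}
 \frac12\int\eta(x)\tau(Lx)\,\nu(dx)\leq A_L+\frac I{12}+o(1)\leq\frac I4+o(1).
\end{equation}

Let $m(x)$ be the limit of the Ces\`aro averages of $2\tau(Lx)$ over
$L=1,2,\dots$ The mean of $\tau$ is $\frac12$, so $m(x)=1$ for irrational $x$ by
equidistribution. For rational $x\notin\Z$ the sequence is periodic and not
identically zero, so $m(x)>0$. Fatou's lemma and~\eqref{eq:takagi} give
$\int\eta m\,d\nu\leq I$. This holds for every choice of $\eta$. Shrinking the
support of $\eta$ to a point shows that $\nu$ has no atoms outside $\Z$. Thus
$m=1$ holds $\nu$-almost everywhere outside $\Z$, and $\int\eta\,d\nu\leq I$.
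\end{proof}

\subsection{Proof of the curvature bound and of differentiability}
\label{subsec:final}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:MA}, an upper bound on the Monge--Amp\`ere measure on an open
set passes to locally uniform limits. Finite convex functions converge locally
uniformly to a finite convex limit as soon as they converge to it on a dense set.

\emph{Regular potentials.} Convolve $F$ with a smooth probability density of
product form, supported in $[-\delta,\delta]^2$, and add $\delta h^2$. The
resulting function $F^\delta$ is smooth and concave in $\rho$, with
$\partial_h^2F^\delta\geq2\delta$. By Proposition~\ref{prop:subharmonic}, it
satisfies $-\partial_\rho^2F^\delta\leq\pi^2\partial_h^2F^\delta$ whenever
$\|\rho\|>\delta$. The function
$\sigma^\delta(\rho,v):=\sup_h(hv-F^\delta(\rho,h))$ is smooth and convex, and
implicit differentiation at the maximiser gives
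\[
 \det D^2\sigma^\delta=-\partial_\rho^2F^\delta/\partial_h^2F^\delta\leq\pi^2
 \qquad\text{for $\|\rho\|>\delta$.}
\]
As $\sigma$ is finite, the concave function $h\mapsto hv-F(\rho,h)$ tends to
$-\infty$ in both directions. Therefore $\sigma^\delta\to\sigma$ as $\delta\to0$.
This proves the bound on $\{u_1\notin\Z\}$. Exchanging the two coordinates proves
it on $\{u_2\notin\Z\}$, and these two sets cover $\R^2\smallsetminus\Z^2$.

\emph{Hard constraints.} Suppose next that each $V_e$ is superlinear, but not
necessarily finite. If $k_0$ is an endpoint of the interval $\{V_e<\infty\}$,
then replace the infinite values beyond $k_0$ by $V_e(k_0)+n(k-k_0)^2$. For large
$n$ this gives regular potentials $V^n\uparrow V$, with surface tensions
$\sigma_n\leq\sigma$. Let $u\in U$, and let $\mu_n$ attain $\sigma_n(u)$ up to
$1/n$. As in the proof of Lemma~\ref{lemma:box}, the mean energies are bounded,
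and the gradients are uniformly integrable. Any subsequential limit $\mu$
therefore has slope $u$. The entropy of each finite box converges, and
$\mathcal S$ is the infimum of the normalised entropies of boxes, so
$\mathcal S$ is upper semicontinuous along the subsequence. The mean energy is
lower semicontinuous by Fatou's lemma and monotone convergence. Hence
$\sigma(u)\leq\lim_n\sigma_n(u)$, and the bound passes to $\sigma$.

\emph{General potentials.} Choose a sequence $(u_j)$ that visits each point of a
countable dense subset of $U$ infinitely often, and let $\mu_j$ attain
$\sigma(u_j)$ up to $1/j$. Some mixture of all the $\mu_j$ has integrable
gradients. By the de la Vall\'ee Poussin criterion, there is a finite, even,
convex, superlinear function $W\geq0$ such that $W(\nabla_e\phi)$ is integrable
for every $\mu_j$. The surface tension of $V+\delta W$ is at least $\sigma$. It
is finite on the dense subset, hence on $U$, and it converges to $\sigma$ on the
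dense subset as $\delta\to0$. The previous case applies to $V+\delta W$, and the
theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:diff}]
By Theorem~\ref{thm:strict} or by hypothesis, $\sigma$ is strictly convex on $U$.
Let $u\in U\smallsetminus\Z^2$ and $p\in\partial\sigma(u)$. For $p'$ close to
$p$, the supremum that defines $f(p')$ is attained at a unique point, which is
close to $u$. Thus $\mathcal R$ is open, and $\nabla f$ is a continuous map from
$\mathcal R$ to $U\smallsetminus\Z^2$. Any compact $E\subset\mathcal R$ is
contained in $\partial\sigma(\nabla f(E))$, so Theorem~\ref{thm:main} gives
$|E|\leq\pi^2|\nabla f(E)|$. This is the asserted lower bound on the
Monge--Amp\`ere measure of $f$.

By Theorem~\ref{thm:MA}, $f$ is not affine on any segment in $\mathcal R$. But it
is affine on the convex set $\partial\sigma(u)\subset\mathcal R$, which is
therefore a single point. So $\sigma$ is differentiable on the open set
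$U\smallsetminus\Z^2$, and its gradient is continuous there by convexity.
\end{proof}

\end{document}
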